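# BAYES-OPTIMAL SYNCHRONIZATION ON ARBITRARY NETWORKS OF WEAK MEASUREMENTS

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the estimation of binary labels from their pairwise products, observed with Gaussian noise along the edges of a weighted graph. This is $\mathbb Z_2$ synchronization, or the Rademacher spiked Wigner model with a general variance profile. We assume only that each edge carries little information and that each vertex carries a bounded amount. We determine the mutual information and the minimum mean-square error over the edges, and we give a polynomial-time estimator that attains this error without side information. The results are uniform over graphs of every size and shape, and they allow degrees that are large constants. When the network has a spectral gap, the same estimator is optimal over all pairs of vertices.

## 1 Introduction

Many data sets record whether two units appear to be alike, while the type of each unit stays hidden. The basic model for such data attaches an unknown sign to each vertex of a graph and a noisy product of two signs to each edge. It is used in community detection (Abbe, Bandeira, Bracher and Singer 2014) and in synchronization (Abbe, Massoulié, Montanari, Sly and Srivastava 2018). It is also a standard model of low-rank matrix estimation with heteroskedastic noise.

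On the complete graph with equal weights the problem is solved. Deshpande, Abbe and Montanari (2017) found the minimum mean-square error. Montanari and Venkataramanan (2021) showed that it is attained by approximate message passing started from the leading eigenvector. Extensions to other networks rely on additional structure.

- Behne and Reeves (2022) and Guionnet, Ko, Krzakala and Zdeborová (2022) obtain information limits for dense profiles built from blocks. The latter assume the profile to be positive semidefinite. Pak, Ko and Krzakala (2023) and Mergny, Ko and Krzakala (2024) analyze algorithms for block profiles.
- Bandeira, Cipolloni, Schröder and van Handel (2024) locate the threshold of a spectral method on deterministic graphs. They impose geometric conditions on the graph, and their bounds require degrees that grow with its size.
- De and Kunisky (2025) give lower bounds for general profiles. Hachem (2023) analyzes message passing on sparse profiles, under conditions that keep the spectral norm of the noise bounded.

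El Alaoui and Montanari (2021) asked how the gap between statistically optimal and computationally feasible estimation depends on the graph. They showed that there is no gap on amenable graphs of bounded typical degree, provided that a small fraction of the labels is revealed. For a general graph without revealed labels, neither the optimal error nor the possibility of attaining it efficiently was known.

In this paper we settle both questions for binary labels and weak Gaussian measurements. The optimal error is given by a system of equations, one per vertex, each involving only that vertex and its neighbors. A polynomial-time estimator attains this error on every graph. We need no block structure, positive semidefiniteness, regularity, expansion or girth, and no relation between the degrees and the number of vertices.

Two difficulties arise at this level of generality. With bounded degrees the noise matrix has unbounded norm, so its extreme eigenvectors mask the signal. Further, a weakly connected network has many informative directions, and an initial estimator must cover all parts of the network at once. We use a convex program to construct artificial observations of the individual labels. We show that they behave like independent side information, up to a sign pattern that is constant across almost all edges. That pattern has negligible entropy, and so the original data can be used again for message passing.

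Several ingredients are borrowed. The deduction of a lower bound from the performance of message passing is the area argument of Deshpande, Abbe and Montanari (2017). Convex relaxation as a remedy for sparsity goes back to Guédon and Vershynin (2016) and Montanari and Sen (2016). The matrix in our program is a vertex-weighted version of the Bethe Hessian of Saade, Krzakala and Zdeborová (2014). Other sources are credited where they are used.

Section 2 sets up the model. Section 3 gives the risk bound and the estimator. Section 4 works out two examples and Section 5 concludes. All proofs are in the supplementary material.

## 2 Label estimation from network data

### 2.1 Data structure

A network on $V=\{1,\dots,n\}$ is a known symmetric matrix $C=(c_{ij})$ with nonnegative entries and zero diagonal. Its edges are the pairs with $c_{ij}>0$. We fix $\Lambda\ge1$, assume throughout that
$$\max_i\sum_j c_{ij}\le\Lambda ,$$
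and write $\delta:=\max_{i,j}c_{ij}$.

Products, ratios, functions and inequalities of vectors are taken coordinatewise. Inner products and norms of vectors are averages:
$$\langle u,v\rangle:=\frac1n\sum_iu_iv_i,\qquad |u|_k:=\Big(\frac1n\sum_i|u_i|^k\Big)^{1/k}.$$
Thus $|Cu|_k\le\Lambda|u|_k$. We write $\|C\|$ for the spectral norm and $\mathbf 1$ for the vector of ones.

### 2.2 Model and risk

The labels $\sigma_1,\dots,\sigma_n$ are independent and uniform on $\{-1,1\}$. We observe the symmetric matrix
$$Y_{ij}=c_{ij}\sigma_i\sigma_j+W_{ij},\qquad W_{ij}=\sqrt{c_{ij}}\,Z_{ij},\tag{1}$$
where the $Z_{ij}$, $i<j$, are independent standard normal variables, independent of $\sigma$. So $c_{ij}$ is the signal-to-noise ratio of an edge. The spiked Wigner model has $c_{ij}=\lambda/n$.

The law of $Y$ is unchanged when all labels in a connected component are reversed. We therefore evaluate an estimator $M=(M_{ij})$ of the products $\sigma_i\sigma_j$ by
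$$R(M):=\frac1n\sum_{i,j}c_{ij}\,\mathbb E(\sigma_i\sigma_j-M_{ij})^2 .$$
On the complete graph this is proportional to the usual matrix mean-square error. Section 3.3 treats the unweighted error over all pairs.

### 2.3 The overlap profile

For $\nu\ge0$ and $\xi\sim N(0,1)$ let
$$F(\nu):=\mathbb E\tanh(\nu+\sqrt\nu\,\xi)=\mathbb E\tanh^2(\nu+\sqrt\nu\,\xi).$$
Then $1-F(\nu)$ is the minimum mean-square error for one label observed at signal-to-noise ratio $\nu$. The function $F$ is continuous, increasing and concave, with $F(0)=0$ and $F(\infty)=1$ (Deshpande, Abbe and Montanari 2017). It is analytic on $(0,\infty)$, so monotonicity and concavity are strict. Also $F(\nu)/\nu\to1$ as $\nu\to0$.

For $p\in[0,1]^n$ define
$$\Psi_C(p):=\tfrac14\langle p,Cp\rangle-\langle\mathbf 1,U(p)\rangle,\qquad U(x):=\tfrac12\int_0^xF^{-1}(t)\,dt .$$

**Theorem 1 (Existence).** *The function $\Psi_C$ has a unique maximizer $q$. It is the largest solution of*
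$$q=F(Cq),\tag{2}$$
*and $q\ne0$ if and only if $\|C\|>1$. For every $\varepsilon>0$ there is $\varepsilon'>0$, depending only on $\varepsilon$ and $\Lambda$, such that $\Psi_C(p)\ge\Psi_C(q)-\varepsilon'$ implies $|p-q|_1\le\varepsilon$.*

We call $q$ the overlap profile and set
$$R_0:=\frac1n\sum_{i,j}c_{ij}(1-q_iq_j).$$

## 3 Risk bound and efficient estimation

### 3.1 Risk bound

Let $I(\sigma;Y)$ denote mutual information, in nats.

**Theorem 2 (Information and risk bound).** *For every $\varepsilon>0$ there is $\delta_0=\delta_0(\varepsilon,\Lambda)>0$ such that, on every network with $\delta\le\delta_0$,*
$$\Big|\frac1nI(\sigma;Y)-\tfrac14\langle\mathbf 1,C\mathbf 1\rangle+\Psi_C(q)\Big|\le\varepsilon ,$$
*and every estimator satisfies $R(M)\ge R_0-\varepsilon$.*

### 3.2 An estimator that attains the bound

The estimator has three tuning constants: $\tau\in\{1/2,1/3,\dots\}$, an integer $T$, and a tolerance $\zeta>0$. Put $A:=(1-\tau)C$ and $\beta:=\tau/(1-\tau)$.

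**Step 1 (Splitting).** Draw an independent copy $W^\circ$ of $W$ and set
$$Y':=(1-\tau)Y+\sqrt{\tau(1-\tau)}\,W^\circ,\qquad Y'':=Y-Y'.$$
Given $\sigma$, these are independent samples from (1) on the networks $A$ and $\beta A$.

**Step 2 (Pruning).** Start from $p=\mathbf 1$. While some $i$ has $(Ap)_i<(1+\tau)p_i$, reduce $p_i$ by $\tau$. Let $V_0$ be the support of the final $p$, and let $n_0:=|V_0|$. In the remaining steps all vectors, matrices and averages are restricted to $V_0$. Define
$$\gamma:=Ap,\qquad a:=p/\gamma,\qquad r=A(p^2+a^2r),\qquad \eta:=\beta\gamma^2/r .$$
The linear system for $r$ has a unique solution, which is positive (see Section S.2).

**Step 3 (Convex program).** Let $H:=\operatorname{diag}(1/a+Aa)-Y'$. Find a positive semidefinite matrix $\Gamma$ such that
$$\frac1{n_0}\operatorname{tr}(H\Gamma)\le\zeta,\qquad |A\operatorname{diag}(\Gamma)-r|_1\le\zeta,\qquad|\operatorname{diag}(\Gamma)|_4\le 8/\tau ,\tag{3}$$
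where $\operatorname{diag}(\Gamma)$ is the vector of diagonal entries. Draw $s\sim N(0,\Gamma)$.

**Step 4 (Artificial observations).** Set $\rho:=A(s^2)$ and
$$y:=\sqrt{\eta/(\beta\rho)}\;\,(Y''s),$$
with $y_i=0$ where $\rho_i=0$.

**Step 5 (Message passing).** Start from $q^{-1}=\hat x^{-1}=0$ and $\hat x^0=\tanh y$, and iterate
$$q^t=F(\eta+Aq^{t-1}),\qquad b^t=A(\mathbf 1-q^t),\qquad \hat x^{t+1}=\tanh\big(y+Y'\hat x^t-b^t\hat x^{t-1}\big).\tag{4}$$

The output is $\hat x:=\hat x^T$, extended by zero outside $V_0$. If $V_0$ is empty, or if Step 3 finds no solution, the output is zero.

We count real arithmetic, Gaussian draws and evaluations of scalar functions as single operations. Step 2 makes at most $n/\tau$ updates. We show below that (3) is feasible with room to spare, with probability close to one, in which case the ellipsoid method solves it in polynomial time (Grötschel, Lovász and Schrijver 1988). We stop that method when its time bound is reached.

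**Theorem 3 (Efficient estimation).** *For every $\varepsilon>0$ there are $\tau$, $T$, $\zeta$ and $\delta_0>0$, depending only on $\varepsilon$ and $\Lambda$, such that*
$$R(\hat x\hat x^\top)\le R_0+\varepsilon$$
*on every network with $\delta\le\delta_0$.*

By Theorems 2 and 3, the minimum risk is within $\varepsilon$ of $R_0$, and a polynomial-time estimator comes within $2\varepsilon$ of the minimum. The threshold $\delta_0$ does not depend on $n$.

Each constraint in (3) has its own role. The first forces the local averages of $s$ to follow the labels, up to a slowly varying factor. The second keeps that factor away from zero on most of $V_0$. The third excludes vectors that concentrate on a few vertices, where the noise is atypical.

### 3.3 Estimation of all pairs

Comparing distant labels requires the network to be connected in a quantitative sense. Let
$$\bar R(M):=\frac1{n^2}\sum_{i,j}\mathbb E(\sigma_i\sigma_j-M_{ij})^2,\qquad \bar q:=\langle\mathbf 1,q\rangle .$$
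When $q>0$, let $\lambda_2$ be the second smallest eigenvalue of the normalized Laplacian of the graph with weights $c_{ij}q_iq_j$.

**Theorem 4 (All pairs).** *For all $\varepsilon,\kappa>0$ there are tuning constants and $\delta_0>0$, depending only on $\varepsilon$, $\kappa$ and $\Lambda$, such that the following holds whenever $\max(\delta,1/n)\le\delta_0$. Every estimator satisfies $\bar R(M)\ge1-\bar q^2-\varepsilon$. If $q>0$ and $\lambda_2\ge\kappa$, then $\bar R(\hat x\hat x^\top)\le1-\bar q^2+\varepsilon$.*

Some connectivity condition is necessary for the upper bound. On a union of many disjoint cliques of equal size, $\bar q$ can be close to one although most pairs cannot be compared.

## 4 Illustrations

### 4.1 Regular networks

Take any $d$-regular graph and give each edge the weight $\lambda/d$. Then $q$ is constant and equals the largest root of $q=F(\lambda q)$. As $d\to\infty$, the minimum mean-square error per edge tends to $1-q^2$, uniformly over all $d$-regular graphs. This limit is below one exactly when $\lambda>1$, which is the Kesten–Stigum threshold.

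Hypercubes, high-dimensional tori, band graphs and graphs of large girth thus share the limiting error of the complete graph, and it is attained in polynomial time on each. For $\lambda>1$, the quantity $\lambda_2$ is the usual spectral gap. Hence every expander of large constant degree also has the complete-graph error over all pairs, up to $\varepsilon$.

### 4.2 Two-way tables with missing entries

Suppose that a rank-one sign matrix is observed on a fixed pattern with $d_1$ entries in each row and $d_2$ in each column, at a small signal-to-noise ratio $c$. The network is bipartite, so $C$ is indefinite. Equation (2) reduces to
$$q_1=F(cd_1q_2),\qquad q_2=F(cd_2q_1).$$
As $c\to0$ with $cd_1$ and $cd_2$ fixed, the optimal error per observed entry tends to $1-q_1q_2$. It is below one exactly when $c^2d_1d_2>1$. The position of the observed entries affects neither this limit nor its computational feasibility.

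## 5 Conclusion

We have determined the optimal accuracy of binary synchronization on an arbitrary network of weak measurements and shown that it is attained in polynomial time. Accuracy over the edges is governed by the local equations (2). Global connectivity matters only when distant labels are compared.

Our proofs use Gaussian noise and known weights. They do not cover networks in which single edges carry a substantial amount of information. We also do not claim that the spectral-gap condition in Theorem 4 is the weakest possible.

---

# SUPPLEMENTARY MATERIAL

The uniform statements are proved by considering an arbitrary sequence of networks with $\delta\to0$. In the lemmas we also have $n\to\infty$. The letter $K$ denotes constants that do not vary along the sequence. For a vector, $o_p(1)$ refers to $|\cdot|_2$ unless stated otherwise.

When analyzing estimators we condition on $\sigma$, multiply the vectors $s,y,\hat x^t$ by $\sigma$, and multiply the $(i,j)$ entries of the data and of $\Gamma$ by $\sigma_i\sigma_j$. This preserves (3), (4) and the law of the noise. Our arguments apply to every rule for selecting a solution of (3) from $Y'$. We may therefore take $\sigma=\mathbf 1$.

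## S.1 Auxiliary results

**Lemma S.1 (Noise bound).** *With probability tending to one, $|\langle u,Wv\rangle|\le K|u|_6|v|_6$ for all $u,v$. In particular, $|Wv|_1\le K|v|_6$.*

*Proof.* Let $u,v$ be indicators of sets with densities $\mu_1,\mu_2$. Then $\langle u,Wv\rangle$ is centered Gaussian with variance at most $2\Lambda\min(\mu_1,\mu_2)/n$. Outside an event of probability at most $4^n\cdot2e^{-2n}$, all such pairs satisfy
$$|\langle u,Wv\rangle|\le\sqrt{8\Lambda}\,(\mu_1\mu_2)^{1/4}.$$
For $u\ge0$ write $u=\int_0^\infty1\{u>t\}\,dt$. The density $\mu(t)$ of $\{u>t\}$ is at most $\min(1,|u|_6^6/t^6)$, so $\int_0^\infty\mu(t)^{1/4}dt\le3|u|_6$. Integrate in both arguments, and split general vectors into positive and negative parts. ∎

Call a nonrandom set of vectors, or of pairs of vectors, *thin* if for each fixed $\varepsilon>0$ it has an $\varepsilon$-net in $|\cdot|_2$ with $e^{o(n)}$ elements. It then has such a net for some $\varepsilon=o(1)$. Products of thin sets are thin, and so are their images under maps with a fixed modulus of continuity.

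A symmetric matrix $M$ with $\|M\|\le K$ and $\operatorname{tr}M^2=o(n)$ maps $|\cdot|_2$-bounded sets to thin sets, because only $o(n)$ of its eigenvalues exceed $\varepsilon$ in modulus. Basak and Mukherjee (2017) use this observation for mean-field models. It applies to $C$, since $\operatorname{tr}C^2\le\delta\Lambda n$.

The next lemma is a version, for delocalized vectors, of the upper bound in the formula of Lehner (1999). Its proof uses a Gaussian comparison similar to that of van Handel (2017).

**Lemma S.2 (Quadratic forms).** *Fix $B\ge1$ and a thin set of pairs $(m,a)$ with $|m|_2\le B$ and $1/B\le a\le B$. Uniformly over these pairs and over $|s|_8\le B$,*
$$\langle s,Ws\rangle\le\langle a,C(s^2)\rangle+\langle1/a,(s-m)^2\rangle+o_p(1).$$

*Proof.* Given $\varepsilon>0$, truncation and rounding move any such $s$ by at most $\varepsilon$ in $|\cdot|_6$ into $\mathcal X^n$, where $\mathcal X\subset[-L,L]$ is a fixed finite set. By Lemma S.1 this changes both sides by $O(\varepsilon)$. It therefore suffices to treat $s\in\mathcal X^n$. Clipping $m$ to $[-L,L]$ then only reduces the right side. After clipping, the right side is Lipschitz in $(m,a)$, so we may restrict $(m,a)$ to a net of size $e^{o(n)}$.

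Partition $\mathcal X^n$ into $e^{o(n)}$ classes such that, on each class, $|C(s^2)-\rho|_2=o(1)$ for one vector $\rho\ge0$. Fix a class and a pair $(m,a)$. With $g$ standard normal, put
$$X_s:=s^\top Ws,\qquad X'_s:=2\sum_ig_i\sqrt{\rho_i}\,s_i .$$
For $s,t$ in the class let $u=s-t$ and $v=(s+t)/2$. Then $s_is_j-t_it_j=u_iv_j+v_iu_j$, so
$$\mathbb E(X_s-X_t)^2=4n\langle u^2,C(v^2)\rangle+4n\langle uv,C(uv)\rangle .$$
Since $v^2\le(s^2+t^2)/2$ and $uv=(s^2-t^2)/2$, this is at most
$$4n\langle u^2,\rho\rangle+2\varepsilon_nn=\mathbb E(X'_s-X'_t)^2+2\varepsilon_nn$$
for some $\varepsilon_n\to0$ common to all classes.

Add an independent $N(0,\varepsilon_nn)$ variable to each $X'_s$. The expected maximum of these additions is $o(n)$. The Sudakov–Fernique inequality states that, of two Gaussian processes with the same means, the one with larger increment variances has the larger expected maximum (Vitale 2000). Together with
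$$2g_i\sqrt{\rho_i}\,(s_i-m_i)-(s_i-m_i)^2/a_i\le a_i\rho_ig_i^2,$$
it gives
$$\mathbb E\max_s\big\{X_s-n\langle1/a,(s-m)^2\rangle\big\}\le n\langle a,\rho\rangle+o(n).$$
As $\operatorname{var}X_s\le2\Lambda L^4n$, Gaussian concentration bounds the probability of exceeding this expectation by $\varepsilon n$ by $\exp(-\varepsilon^2n/(4\Lambda L^4))$. A union bound over classes and pairs finishes the proof. ∎

We next need state evolution (Bolthausen 2014; Bayati and Montanari 2011) with no condition on the rate at which $\delta\to0$.

Let $\xi\sim N(0,I_n)$ be independent of $W$. For $t\ge0$ let $f_{t,i}:\mathbb R^2\to\mathbb R$ be smooth. Assume that its value at the origin and its derivatives of each positive order are bounded, uniformly in $i$ and along the sequence. Write $f'_{t,i}$ for the derivative in the first argument.

Put $z_i^0=0$. Let $(z_i^1,z_i^2,\dots)$ be centered Gaussian, independent across $i$ and of $\xi$, with
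$$\mathbb E\,z_i^{s+1}z_i^{t+1}=\sum_jc_{ij}\,\mathbb E\,f_{s,j}(z_j^s,\xi_j)f_{t,j}(z_j^t,\xi_j).$$
Finally let $b_i^t:=\sum_jc_{ij}\,\mathbb Ef'_{t,j}(z^t_j,\xi_j)$.

**Lemma S.3 (State evolution).** *There are functions $w^0=0,w^1,w^2,\dots$ of $(W,\xi)$ such that, with $x_i^t:=f_{t,i}(w_i^t,\xi_i)$ and $x^{-1}:=0$, the following hold for each fixed $t$.*

*(a) $w^{t+1}=Wx^t-b^tx^{t-1}+o_p(1)$.*

*(b) Let $\varphi_j$ be $C^1$ functions that, with their gradients, are bounded by a common polynomial. Let $u_j$ be nonrandom, with $\sum_j|u_j|\le K$ and $\max_j|u_j|\to0$. Then, in every $L^k$ with $k<\infty$,*
$$\sum_ju_j\big\{\varphi_j(w_j^0,\dots,w_j^t,\xi_j)-\mathbb E\varphi_j(z_j^0,\dots,z_j^t,\xi_j)\big\}\to0 .$$

Because the sequence of weights is arbitrary, (b) holds uniformly over the rows of $C$.

*Proof.* For an edge $e$ let $\partial_e:=\partial/\partial Z_e$, and let $\partial_e^*:=Z_e-\partial_e$ be its adjoint. Define
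$$w_i^{t+1}:=\sum_j\sqrt{c_{ij}}\,\partial^*_{ij}x_j^t .$$

Let $\|X\|_{l,k}$ be the sum of the $L^k$ norms of $X$ and of the Hilbert–Schmidt norms of its first $l$ derivatives in $(Z,\xi)$. By Meyer's inequalities, the Gaussian divergence is bounded from the $(l+1,k)$ norm to the $(l,k)$ norm, with constants free of the dimension (Nualart 2006, Proposition 1.5.7). For $k\ge2$, Minkowski's inequality then gives
$$\Big\|\sum_j\sqrt{c_{ij}}\,\partial_{ij}^*X_j\Big\|_{l,k}^2\le K_{l,k}\sum_jc_{ij}\|X_j\|_{l+1,k}^2 .\tag{S.1}$$
Write $X=\mathcal O(\alpha)$ if each norm $\|X\|_{l,k}$ is at most a constant times $\alpha$. These bounds multiply under products, by Hölder's inequality. Induction with (S.1) and the chain rule gives $w_i^t,x_i^t=\mathcal O(1)$.

We claim that
$$\partial_ew_i^t=\begin{cases}\sqrt{c_e}\,x_j^{t-1}+\mathcal O(\sqrt{\delta c_e})&\text{if }e=\{i,j\},\\ \mathcal O(\sqrt{\delta c_e})&\text{if }i\notin e.\end{cases}\tag{S.2}$$
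This is trivial for $t=0$. If it holds for $t$, then $\partial_ex_j^t$ is $\mathcal O(\sqrt{c_e})$ for the two vertices $j\in e$, and $\mathcal O(\sqrt{\delta c_e})$ for all others. We have $\partial_e\partial_{e'}^*=\partial_{e'}^*\partial_e+1\{e=e'\}$. So $\partial_ew_i^{t+1}$ equals the stated leading term plus $\sum_j\sqrt{c_{ij}}\,\partial_{ij}^*\partial_ex_j^t$. By (S.1), the squared norms of this remainder are at most $K(2\delta c_e+\Lambda\delta c_e)$. This proves (S.2).

Next we show by induction on $t$ that, for any two distinct vertices, the joint law of their variables $(w^0,\dots,w^t,\xi)$ is asymptotically that of $(z^0,\dots,z^t,\xi)$, in the sense that the difference of characteristic functions tends to zero.

This assertion implies (b) at level $t$. To see this, pass to subsequences along which the covariances converge and the test functions converge locally uniformly. The moment bounds then show that the terms in braces have vanishing means and vanishing pairwise covariances, uniformly in the vertices. Since $\sum_ju_j^2\to0$, the sum tends to zero in $L^2$. Its higher moments are bounded, so it tends to zero in every $L^k$.

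The assertion is trivial for $t=0$. Assume it for $t$, and let $J$ be a set of two vertices. Put
$$\Phi:=\exp\Big(\mathrm i\sum_{i\in J}\Big[\theta_i'\xi_i+\sum_{s=0}^t\theta_{is}w_i^{s+1}\Big]\Big).$$
For $i\in J$ and $s\le t$, adjointness and (S.2) give
$$\mathbb E\,w_i^{s+1}\Phi=\sum_j\sqrt{c_{ij}}\,\mathbb E\,x_j^s\,\partial_{ij}\Phi=\mathrm i\sum_{s'=0}^t\theta_{is'}\,\mathbb E\Big[\Phi\sum_jc_{ij}x_j^sx_j^{s'}\Big]+O(\sqrt\delta),$$
locally uniformly in $\theta$. Here the remainders in (S.2) contribute $O(\sqrt\delta\sum_jc_{ij})$, and the edge inside $J$ contributes a further $O(\delta)$.

By (b) at level $t$, the inner sum may be replaced by $\mathbb Ez_i^{s+1}z_i^{s'+1}$. Hence $\nabla_\theta\mathbb E\Phi=-\Sigma\theta\,\mathbb E\Phi+o(1)$, where $\Sigma$ is the covariance matrix of the corresponding $z$ variables. Integration along rays yields
$$\mathbb E\Phi=\exp\big(-\tfrac12\theta^\top\Sigma\theta-\tfrac12\textstyle\sum_{i\in J}\theta_i'^2\big)+o(1).$$
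This completes the induction and proves (b).

Finally, (S.2) gives
$$(Wx^t)_i-w_i^{t+1}=\sum_j\sqrt{c_{ij}}\,\partial_{ij}x_j^t=x_i^{t-1}\sum_jc_{ij}f'_{t,j}(w_j^t,\xi_j)+\mathcal O(\sqrt\delta).$$
By (b), the right side is $b_i^tx_i^{t-1}+o(1)$ in $L^2$, uniformly in $i$. This proves (a). ∎

**Lemma S.4 (Message passing).** *Let $\eta$ be nonrandom with $0<\eta_0\le\eta\le K$. Define $q^t$ and $b^t$ by (4), with $C$ in place of $A$.*

*(a) The function $\Psi_C(p)+\frac12\langle\eta,p\rangle$ has a unique maximizer $q^\eta$, and $0\le q^\eta-q^t\le\vartheta^t$, where $\vartheta:=\Lambda/(\Lambda+\eta_0)$.*

*(b) Suppose that (4) is run on inputs $(Y',y)$ satisfying*
$$|y-\eta-\sqrt\eta\,\xi|_1+\sup_{|v|_\infty\le1}|(Y'-C-W)v|_1=o_p(1).$$
*Then, for each fixed $t$, $|\hat x^t-x^t|_1=o_p(1)$ for a random vector $x^t\in[-1,1]^n$. Both $v=x^t$ and $v=(x^t)^2$ satisfy*
$$Cv=Cq^t+o_p(1),\qquad\langle u,v\rangle=\langle u,q^t\rangle+o_p(1)\tag{S.3}$$
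*for every bounded nonrandom $u$.*

*Proof.* (a) Any maximizer $q^\eta$ is interior and solves $q^\eta=F(\nu)$, where $\nu:=\eta+Cq^\eta$. Monotonicity gives $q^t\le q^\eta$ by induction.

Let $\nu^t:=\eta+Cq^{t-1}$. We show that $\nu^t\ge(1-\vartheta^t)\nu$, which is trivial for $t=0$. If it holds for $t$, concavity gives $q^t\ge(1-\vartheta^t)q^\eta$. Since $Cq^\eta\le\vartheta\nu$, it follows that
$$\nu^{t+1}\ge\nu-\vartheta^tCq^\eta\ge(1-\vartheta^{t+1})\nu .$$
This proves the bound, and uniqueness follows because $q^t$ does not depend on the maximizer chosen.

(b) Apply Lemma S.3 with $f_{t,i}(w,\xi)=\tanh(\nu_i^t+\sqrt{\eta_i}\,\xi+w)$. By induction, $\operatorname{var}z_i^t=\nu_i^t-\eta_i$, and the expectations of $f_{t,i}$, $f_{t,i}^2$ and $f'_{t,i}$ are $q_i^t$, $q_i^t$ and $1-q_i^t$. Thus Lemma S.3 gives (S.3) and
$$x^{t+1}=\tanh\big(\eta+\sqrt\eta\,\xi+(C+W)x^t-b^tx^{t-1}\big)+o_p(1).$$
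Let $e_t:=|\hat x^t-x^t|_1$, so that $|\hat x^t-x^t|_6\le2e_t^{1/6}$. By Lemma S.1,
$$e_{t+1}\le\Lambda e_t+Ke_t^{1/6}+\Lambda e_{t-1}+o_p(1).$$
As $e_{-1}=0$ and $e_0=o_p(1)$, the claim follows. ∎

## S.2 The initial estimator

In this section $\tau$ is fixed and $V_0$ is nonempty. At a vertex where $p$ is largest, $Ap\ge p$ forces $n_0\ge1/\delta$. So the preceding lemmas apply to the network $A$ on $V_0$. We work on that network and write $n$ for $n_0$. The data are
$$Y'=A+W,\qquad Y''=\beta A+\sqrt\beta\,W'',$$
where $W_{ij}=\sqrt{A_{ij}}\,Z_{ij}$ and $W''$ is an independent copy of $W$.

Step 2 ensures that $\tau\le p\le1$, $\tau\le\gamma\le\Lambda$ and $\tau/\Lambda\le a\le1/(1+\tau)$. The operator $Pv:=A(a^2v)$ preserves nonnegativity and satisfies
$$P\gamma=A(ap)\le\frac\gamma{1+\tau},\qquad\langle p,|Pv|\rangle\le\langle ap,|v|\rangle\le\frac{\langle p,|v|\rangle}{1+\tau}.\tag{S.4}$$
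Hence $r=\sum_{k\ge0}P^kA(p^2)$ is the unique solution of its defining equation. Using also $\gamma^2\le\Lambda A(p^2)\le\Lambda r$, we obtain
$$\tau^2\le r\le\frac{1+\tau}\tau\,\gamma,\qquad p^2+a^2r\le\frac2\tau,\qquad\frac{\beta\tau^2}2\le\eta\le\beta\Lambda .\tag{S.5}$$

**Lemma S.5 (Feasibility).** *Fix $\zeta>0$. With probability tending to one, (3) has a solution with $\zeta/2$ and $7/\tau$ in place of $\zeta$ and $8/\tau$.*

*Proof.* Apply Lemma S.3 with $f_{t,i}(w,\xi)=p_i+a_iw$. Then $x^t=p+aw^t$ and $b^t=Aa$. The vectors $v^t:=\mathbb E(z^t)^2$ and $e^t:=\mathbb E(z^{t+1}-z^t)^2$ satisfy
$$v^0=0,\quad v^{t+1}=A(p^2)+Pv^t,\qquad e^0=A(p^2),\quad e^{t+1}=Pe^t .$$
By (S.4), $0\le r-v^t\le K(1+\tau)^{-t}$ and $e^t\le K(1+\tau)^{-t}$, with $K$ free of $t$.

We have $x^t/a=\gamma+w^t$ and $Ax^t=\gamma+o_p(1)$. For $t\ge1$, Lemma S.3(a) therefore gives
$$Hx^t=(w^t-w^{t+1})+(Aa)\,a\,(w^t-w^{t-1})+o_p(1).$$
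By Lemma S.3(b),
$$|Hx^t|_2\le K(1+\tau)^{-t/2}+o_p(1),\qquad A\big((x^t)^2\big)=v^{t+1}+o_p(1).$$
Any Gaussian variable $X$ satisfies $\mathbb EX^8\le105(\mathbb EX^2)^4$. So (S.5) gives $|(x^t)^2|_4\le105^{1/4}\cdot2/\tau+o_p(1)$, and $2\cdot105^{1/4}<7$. Take $\Gamma=x^t(x^t)^\top$ for a large fixed $t$. ∎

Adding a small multiple of the identity to this solution shows that, with probability tending to one, the feasible set of (3) contains a ball of inverse-polynomial radius. That set lies in a ball of polynomial radius and has an efficient separation procedure. So Step 3 succeeds with probability tending to one.

In the next two lemmas both $\delta\to0$ and $\zeta\to0$. Statements in probability are understood on the event that Step 3 succeeds.

**Lemma S.6 (Structure of the solution).** *Let $\phi:=As/\gamma$. Then*
$$\frac1n\sum_{i,j}A_{ij}(\phi_i-\phi_j)^2=o_p(1),\qquad|\rho-r\phi^2|_1=o_p(1).\tag{S.6}$$

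*Proof.* For pairs $(m,a')$ in a thin set as in Lemma S.2, and for $|s|_8$ bounded, that lemma gives
$$\langle s,Hs\rangle\ge\langle1/a,s^2\rangle-\langle1/a',(s-m)^2\rangle+\langle a-a',A(s^2)\rangle-\langle s,As\rangle-o_p(1).\tag{S.7}$$
We apply this twice.

Let $S_{ij}:=\sqrt{a_i}\,A_{ij}\sqrt{a_j}$ and $u:=s/\sqrt a$. The nonnegative matrix $S$ has the positive eigenvector $p/\sqrt a$ with eigenvalue one, so its spectrum lies in $[-1,1]$. Let $S_+$ and $|S|$ be its spectral positive part and absolute value, and put
$$Q(s):=\langle u,(|S|-S_+^2)u\rangle\ge0 .$$
First take $a'=a$ and $m=\sqrt a\,S_+u$. These pairs form a thin set as $s$ ranges over $|s|_8\le1$, because $\operatorname{tr}S_+^2\le\operatorname{tr}A^2$. The right side of (S.7) becomes $Q(s)-o_p(1)$. By homogeneity there is $\varepsilon_n\to0$ such that, with probability tending to one,
$$\langle s,Hs\rangle+\varepsilon_n|s|_8^2\ge Q(s)\quad\text{for all }s .$$

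For $s\sim N(0,\Gamma)$, the constraints (3) give $\mathbb E(|s|_8^8\mid Y')\le K$ and $\mathbb E(\langle s,Hs\rangle\mid Y')\le\zeta$. Markov's inequality, applied to the nonnegative left side above, yields
$$|s|_8=O_p(1),\qquad\langle s,Hs\rangle=o_p(1),\qquad Q(s)=o_p(1).$$
On $[-1,1]$ we have $\mu^2(1-\mu)\le|\mu|(1-\mu)\le2(|\mu|-\mu_+^2)$. Since $Su=p\phi/\sqrt a$,
$$\frac1{2n}\sum_{i,j}A_{ij}p_ip_j(\phi_i-\phi_j)^2=\langle Su,(I-S)Su\rangle\le2Q(s).$$
This proves the first part of (S.6). The same scalar inequality gives $\langle u,(S-S^2)u\rangle=o_p(1)$.

For the second application, fix $\theta\in(0,1/2]$. Let $\chi$ range over the thin set $\{Av/\Lambda:|v|_\infty\le1\}$. With $h:=As$, take
$$1/a'=1/a-\theta\chi,\qquad m=a'h .$$
For $|s|_8$ bounded these pairs form a thin set, because $h$ ranges over a thin set that is bounded in $|\cdot|_8$, and $a'$ over a thin set that is bounded in $|\cdot|_\infty$. Now (S.7) reads
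$$\langle s,Hs\rangle\ge\theta\langle\chi,s^2\rangle-\langle a'-a,h^2+\rho\rangle+\langle u,(S-S^2)u\rangle-o_p(1).$$
Since $a'-a=\theta\chi a^2+O(\theta^2)$, it follows that
$$\sup_\chi\,\langle\chi,s^2-a^2(h^2+\rho)\rangle\le K\theta|s|_2^2+o_p(1).$$
The left side equals $\Lambda^{-1}|A(s^2-a^2h^2-a^2\rho)|_1$. As $\theta$ is arbitrary and $ah=p\phi$, we conclude that
$$|\rho-A(p^2\phi^2)-P\rho|_1=o_p(1).$$

The vector $r\phi^2$ satisfies the same approximate equation. Indeed, the $i$th entry of $r\phi^2-A(p^2\phi^2)-P(r\phi^2)$ is
$$\sum_jA_{ij}(p_j^2+a_j^2r_j)(\phi_i^2-\phi_j^2).$$
This vector is $o_p(1)$ in $|\cdot|_1$, by the Cauchy–Schwarz inequality and the first part of (S.6). Subtract the two equations and use the contraction in (S.4) to obtain the second part. ∎

**Lemma S.7 (Reduction to side information).** *On an enlarged probability space there are a sign vector $\omega$, a copy $\tilde W$ of $W$, and a standard normal vector $\tilde\xi$ independent of $\tilde W$, such that*
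$$\frac1n\sum_{i,j}A_{ij}1\{\omega_i\ne\omega_j\}=o_p(1),\tag{S.8}$$
$$|\omega y-\eta-\sqrt\eta\,\tilde\xi|_1+\frac1n\sum_{i,j}|\omega_i\omega_jY'_{ij}-A_{ij}-\tilde W_{ij}|=o_p(1).\tag{S.9}$$

*Proof.* We proceed in four steps.

*Few coordinates are small.* Given $\Gamma$, the variable $\rho_i$ is a nonnegative Gaussian quadratic form. Its mean is $\bar\rho_i=(A\operatorname{diag}\Gamma)_i$, which is the sum of its eigenvalues $\mu_k$. If $\bar\rho_i>0$, then
$$\mathbb P(\rho_i\le t\mid\Gamma)\le e\,\mathbb E(e^{-\rho_i/t}\mid\Gamma)=e\prod_k(1+2\mu_k/t)^{-1/2}\le2\sqrt{t/\bar\rho_i}.$$
By (3) and (S.5), $\bar\rho_i\ge\tau^2/2$ for all but $o(n)$ vertices. So the fraction of vertices with $\rho_i\le t$ vanishes in probability when we pass first to the limit along the sequence and then let $t\to0$. By (S.6), the same holds for the fraction with $|\phi_i|\le t$.

*The sign vector.* Take first $\omega=\operatorname{sign}\phi$, with $\operatorname{sign}0=1$. An edge with $\omega_i\ne\omega_j$ either meets $\{|\phi|\le t\}$ or has $|\phi_i-\phi_j|>2t$. Thus (S.8) follows from (S.6). We also have
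$$\big|As/\sqrt\rho-\omega\gamma/\sqrt r\big|_1=o_p(1),\tag{S.10}$$
where ratios with $\rho_i=0$ are set to zero. Indeed, both vectors are bounded by $\sqrt\Lambda$, and where $\rho_i>t$ their entries differ by at most $\sqrt\Lambda\,|\rho_i-r_i\phi_i^2|/t$.

The set $\{As/\gamma:|s|_2\le B\}$ is thin for each $B$, and remains so when $B\to\infty$ slowly. Redefine $\omega$ as the sign vector of the point nearest to $\phi$ in an $o(1)$-net of this set with $e^{o(n)}$ elements. This changes $o_p(n)$ coordinates, so (S.8) and (S.10) persist. If Step 3 fails, put $s=0$ and $\omega=\mathbf 1$. Now $\omega$ is a function of $(Y',s)$ with values in a nonrandom set $\Omega$ such that $\log|\Omega|=o(n)$.

*The vertex noise.* We have $y=\sqrt\eta\,(\sqrt\beta\,As/\sqrt\rho+\xi')$, where $\xi':=W''s/\sqrt\rho$. Given $(Y',s)$, the vector $\xi'$ is centered Gaussian. Its covariance $\Sigma$ satisfies
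$$\Sigma_{ii}=1\{\rho_i>0\},\qquad\Sigma_{ij}^2=\pi_{ij}\pi_{ji}\quad(i\ne j),\qquad\pi_{ij}:=A_{ij}s_j^2/\rho_i .$$
The rows of $\pi$ sum to at most one. Call $i$ bad if $\rho_i\le t$ or $s_i^2\ge1/t$. If neither $i$ nor $j$ is bad, then $\pi_{ji}\le\delta/t^2$. Hence
$$\operatorname{tr}(\Sigma-I)^2\le n\delta/t^2+3\,\#\{\text{bad vertices}\},$$
and so $\operatorname{tr}(\Sigma-I)^2=o_p(n)$.

Write $\xi'=\Sigma^{1/2}\xi$, with $\xi$ standard normal and independent of $(Y',s)$. Since $\operatorname{tr}(\Sigma^{1/2}-I)^2\le\operatorname{tr}(\Sigma-I)^2$, we have $\xi'=\xi+o_p(1)$. The vector $\tilde\xi:=\omega\xi$ is again standard normal and independent of $(Y',s)$. Together with (S.10) and $\eta=\beta\gamma^2/r$, this controls the first term in (S.9).

*The edge noise.* Let $Z^\omega_{ij}:=\omega_i\omega_jZ_{ij}$. For every Borel set $E$,
$$\mathbb P(Z^\omega\in E)\le\sum_{w\in\Omega}\mathbb P(Z^w\in E)=|\Omega|\,\mathbb P(Z\in E).$$
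So the law of $Z^\omega$ has relative entropy at most $\log|\Omega|$ with respect to the standard Gaussian law. By Talagrand (1996), the squared quadratic Wasserstein distance to that law is at most twice the relative entropy. There is thus a standard Gaussian array $\tilde Z$ with
$$\mathbb E\sum_{i<j}(Z^\omega_{ij}-\tilde Z_{ij})^2\le2\log|\Omega|=o(n).$$
We generate $\tilde Z$ from $Z^\omega$ and fresh randomness, so that it is independent of $\tilde\xi$. Put $\tilde W_{ij}:=\sqrt{A_{ij}}\,\tilde Z_{ij}$. By the Cauchy–Schwarz inequality,
$$\frac1n\sum_{i,j}|\omega_i\omega_jW_{ij}-\tilde W_{ij}|\le\Big(\frac\Lambda n\sum_{i\neq j}(Z_{ij}^\omega-\tilde Z_{ij})^2\Big)^{1/2}=o_p(1).$$
Combined with (S.8), this controls the second term in (S.9). ∎

## S.3 Proofs

**PROOF OF THEOREM 1 (EXISTENCE)**

Let $\mathcal I(\nu)$ be the information in one label observed at signal-to-noise ratio $\nu$. The I-MMSE identity of Guo, Shamai and Verdú (2005) states that the derivative of mutual information in the signal-to-noise ratio of a Gaussian observation is half the minimum mean-square error of its signal. Thus $\mathcal I'=(1-F)/2$, which gives
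$$U(1)=\mathcal I(\infty)=\log2,\qquad\mathcal I(\nu)=\tfrac\nu2-\max_{x\in[0,1]}\big\{\tfrac{\nu x}2-U(x)\big\}.\tag{S.11}$$
In particular $\Psi_C$ is continuous on $[0,1]^n$ and has a maximizer $q$.

We have $2n\,\partial_i\Psi_C(q)=(Cq)_i-F^{-1}(q_i)$. This is nonnegative at $q_i=0$ and tends to $-\infty$ as $q_i\to1$. So $q$ solves (2), and $q\le F(\Lambda)<1$.

Let $g(x):=F^{-1}(x)/x$ and $g(0):=1$. This function is continuous and strictly increasing on $[0,1)$, and $Cq=g(q)q$. We claim that
$$\langle p,Cp\rangle\le\langle g(q),p^2\rangle\qquad\text{for all }p\ge0 .\tag{S.12}$$
By (2), on each connected component $q$ is either positive or identically zero. In the first case, the component contributes
$$\frac1{2n}\sum_{i,j}c_{ij}q_iq_j\,(p_i/q_i-p_j/q_j)^2\ge0$$
to the right side minus the left side. In the second case, replace $q$ by $tp$ on that component and let $t\to0$. The inequality then follows from the optimality of $q$ and $U(x)=x^2/4+o(x^2)$.

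Equality holds in (S.12) at $p=q$. Therefore
$$\Psi_C(q)-\Psi_C(p)\ge\frac1n\sum_iD(p_i,q_i),\qquad D(x,x'):=\frac12\int_{x'}^xt\,\big(g(t)-g(x')\big)\,dt .$$
The function $D$ is continuous on the compact set $[0,1]\times[0,F(\Lambda)]$, vanishes on the diagonal and is positive elsewhere. This gives uniqueness and the final assertion of the theorem.

Iterating (2) from $\mathbf 1$ gives its largest solution $p\ge q$. By (S.12), $\langle g(p),p^2\rangle=\langle p,Cp\rangle\le\langle g(q),p^2\rangle$, so $p=q$. If $q=0$, then (S.12) applied to a Perron vector gives $\|C\|\le1$. If $q\ne0$, then $\langle q,Cq\rangle=\langle g(q),q^2\rangle>|q|_2^2$, so $\|C\|>1$. ∎

**PROOF OF THEOREM 2 (INFORMATION AND RISK BOUND)**

Along a subsequence with bounded $n$, all quantities in the theorem vanish as $\delta\to0$. So assume that $n\to\infty$.

Consider the experiment (1) on the network $tC$, supplemented by $\eta\sigma+\sqrt\eta\,\xi$ for a scalar $\eta\ge0$. Let $J(t,\eta)$ be its mutual information divided by $n$. Define
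$$B(t,\eta):=\tfrac t4\langle\mathbf 1,C\mathbf 1\rangle+\tfrac\eta2-\max_p\big\{\Psi_{tC}(p)+\tfrac\eta2\langle\mathbf 1,p\rangle\big\}.$$
For $\eta>0$ the maximizer $q'$ is unique by Lemma S.4(a). The envelope theorem gives
$$4\,\partial_tB=\langle\mathbf 1,C\mathbf 1\rangle-\langle q',Cq'\rangle,\qquad2\,\partial_\eta B=1-\langle\mathbf 1,q'\rangle .$$

By the I-MMSE identity, $4\,\partial_tJ$ is the minimum of $R$ in this experiment, with loss weights $C$. Likewise, $2\,\partial_\eta J$ is the minimum of $\mathbb E|\sigma-x|_2^2$. For $\sigma=\mathbf 1$, the two losses of a vector $x$ are
$$\langle\mathbf 1,C\mathbf 1\rangle-2\langle x,Cx\rangle+\langle x^2,C(x^2)\rangle\quad\text{and}\quad1-2\langle\mathbf 1,x\rangle+\langle\mathbf 1,x^2\rangle .\tag{S.13}$$
Use message passing with the actual side information and a large fixed number of iterations. Lemma S.4 gives, for fixed $t,\eta>0$,
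$$\partial_tJ\le\partial_tB+o(1),\qquad\partial_\eta J\le\partial_\eta B+o(1).$$
All these derivatives are bounded, so the inequalities may be integrated over bounded intervals.

By (S.11), $J(0,\eta)=B(0,\eta)$. Integration in $t$ gives $J(1,\eta)\le B(1,\eta)+o(1)$. Integration in $\eta$ gives, for any fixed $L>\eta$,
$$J(1,\eta)-B(1,\eta)\ge J(1,L)-B(1,L)-o(1)\ge\mathcal I(L)-\log2-o(1).$$
In the last step we discarded the edge data in $J$ and took $p=\mathbf 1$ in $B$. Letting $L\to\infty$ shows that $J(1,\eta)=B(1,\eta)+o(1)$. Both functions are $\frac12$-Lipschitz in $\eta$, so this extends to $\eta=0$. That is the information formula.

For the risk bound, let $\tilde C$ be any network with row sums at most $\Lambda$ and largest entry tending to zero. Let $\tilde R$ be the minimum risk in experiment (1) on $C$ when the loss has weights $\tilde C$. The information per vertex on the network $C+h\tilde C$ has derivative at most $\tilde R/4$ for $h\ge0$, because more data reduce the minimum error.

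Let $q_h$ maximize $\Psi_{C+h\tilde C}$. For fixed $h\in(0,1]$, the information formula and $\Psi_C(q)\ge\Psi_C(q_h)$ give
$$\tilde R\ge\langle\mathbf 1,\tilde C\mathbf 1\rangle-\tfrac4h\big\{\Psi_{C+h\tilde C}(q_h)-\Psi_C(q)\big\}-o(1)\ge\langle\mathbf 1,\tilde C\mathbf 1\rangle-\langle q_h,\tilde Cq_h\rangle-o(1).$$
Also $\Psi_C(q_h)\ge\Psi_C(q)-h\Lambda/4$. By Theorem 1, $|q_h-q|_1\to0$ uniformly as $h\to0$. Hence
$$\tilde R\ge\langle\mathbf 1,\tilde C\mathbf 1\rangle-\langle q,\tilde Cq\rangle-o(1).\tag{S.14}$$
Take $\tilde C=C$. ∎

**PROOF OF THEOREM 3 (EFFICIENT ESTIMATION)**

Averages are again over $V$, and vectors defined on $V_0$ are extended by zero.

We first show that pruning loses little. Let $p^*$ maximize $\Psi_A(p)-\tau\langle\mathbf 1,p\rangle$ over $[0,1]^n$. On its support,
$$Ap^*=F^{-1}(p^*)+2\tau\ge p^*+2\tau .$$
Round $p^*$ up to multiples of $\tau$, and call the result $p^\circ$. On the same support, $Ap^\circ\ge p^\circ+\tau\ge(1+\tau)p^\circ$. As long as $p\ge p^\circ$, Step 2 therefore never reduces a coordinate at which $p_i=p_i^\circ$. So $p\ge p^\circ$ throughout, and $V_0$ contains the support of $p^*$.

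Let $q^\eta$ maximize $\Psi_A(p)+\frac12\langle\eta,p\rangle$ over vectors supported on $V_0$. Since $0\le\eta\le2\tau\Lambda$,
$$\Psi_C(q^\eta)\ge\Psi_A(q^\eta)\ge\Psi_A(p^*)-\tau\Lambda\ge\Psi_A(q)-\tau-\tau\Lambda\ge\Psi_C(q)-(1+2\Lambda)\tau .$$
Given $\varepsilon_1>0$, Theorem 1 provides $\tau$ with $|q^\eta-q|_1\le\varepsilon_1/2$. Lemma S.4(a) and (S.5) then provide $T$ such that
$$|q^T-q|_1\le\varepsilon_1.\tag{S.15}$$
Both choices depend only on $\varepsilon_1$ and $\Lambda$. If $V_0$ is empty, (S.15) holds with $q^T=0$, and the zero estimator has risk at most $R_0+2\Lambda\varepsilon_1$. So assume that $V_0$ is nonempty.

Let $\delta\to0$ and $\zeta\to0$, and work on the event that Step 3 succeeds. Since $\tanh$ is odd, running (4) on the inputs $(\omega_i\omega_jY'_{ij})$ and $\omega y$ produces $\omega\hat x^t$. By Lemma S.7, these inputs satisfy the hypothesis of Lemma S.4(b) on the network $A$ restricted to $V_0$. Hence
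$$|\omega\hat x-x^T|_1=o_p(1),\tag{S.16}$$
where $x^T$ satisfies (S.3) on that network.

By (S.8), the losses of $\hat x$ and $\omega\hat x$ differ by $o_p(1)$. The matrix $C$ is a fixed multiple of $A$, and all the vectors involved vanish outside $V_0$. So (S.3), (S.13), (S.15) and (S.16) show that the loss of $\hat x$ equals
$$\langle\mathbf 1,C\mathbf 1\rangle-\langle q^T,Cq^T\rangle+o_p(1)\le R_0+2\Lambda\varepsilon_1+o_p(1).$$

This holds along every sequence with $\delta,\zeta\to0$. Consequently there is a fixed $\zeta>0$ such that, for all small enough $\delta$, the probability that Step 3 succeeds and the loss exceeds $R_0+3\Lambda\varepsilon_1$ is at most $\varepsilon_1$. For this $\zeta$, Lemma S.5 shows that Step 3 fails with probability at most $\varepsilon_1$ once $\delta$ is small enough. The loss never exceeds $4\Lambda$, so the risk is at most $R_0+11\Lambda\varepsilon_1$. Take $\varepsilon_1=\varepsilon/(11\Lambda)$. ∎

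**PROOF OF THEOREM 4 (ALL PAIRS)**

The lower bound is (S.14) with $\tilde c_{ij}=1/n$ for $i\ne j$.

For the upper bound we keep the setting of the preceding proof. If $V_0$ is empty, then $\bar q\le\varepsilon_1$ and the zero estimator suffices. Otherwise extend $\omega$ by one outside $V_0$. By (S.8) and (S.15),
$$\frac1n\sum_{i,j}c_{ij}q_iq_j1\{\omega_i\ne\omega_j\}\le2\Lambda\varepsilon_1+o_p(1).$$
Of the two sets $\{\omega=1\}$ and $\{\omega=-1\}$, let $N$ be the one with the smaller total degree under the weights $c_{ij}q_iq_j$. The variational characterization of $\lambda_2$, applied to $1_N$, gives
$$\langle q^2,1_N\rangle\le\langle q\,(Cq),1_N\rangle\le2\Lambda\varepsilon_1/\kappa+o_p(1).$$
For any $t>0$, (S.3) and (S.15) now yield
$$\langle|x^T|,1_N\rangle\le\frac{\langle q^2,1_N\rangle}{t^2}+\big\langle(x^T)^2,1\{q<t\}\big\rangle^{1/2}\le\frac{2\Lambda\varepsilon_1}{\kappa t^2}+\sqrt{t+\varepsilon_1}+o_p(1).$$
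The right side is arbitrarily small when $t$, and then $\varepsilon_1$, are chosen small.

Since $\omega$ is constant outside $N$, it follows from (S.3), (S.15) and (S.16) that both $|\langle\mathbf 1,\hat x\rangle|$ and $\langle\mathbf 1,\hat x^2\rangle$ are arbitrarily close to $\bar q$, up to $o_p(1)$. The loss over all pairs is
$$1-2\langle\mathbf 1,\hat x\rangle^2+\langle\mathbf 1,\hat x^2\rangle^2 ,$$
which is then arbitrarily close to $1-\bar q^2$. This loss is bounded by four. Choosing $\zeta$ and $\delta_0$ as in the proof of Theorem 3 completes the argument. ∎
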